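\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lin}{\Lambda_{\rm in}}
\newcommand{\Lout}{\Lambda_{\rm out}}
\DeclareMathOperator{\dv}{div}

\title[The critical exponent for intermediate sum conditions]{The critical exponent for reaction-diffusion systems with Lyapunov functions and intermediate sum conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
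\begin{abstract}
We determine the largest order of an intermediate sum condition that guarantees bounded solutions for reaction-diffusion systems with a convex Lyapunov function. This exponent $r_c$ depends only on the dimension and on the ratio of the extreme diffusion coefficients, and is given by an eigenvalue problem for the Ornstein--Uhlenbeck operator. Solutions are global for $r<r_c$, and also for $r=r_c$ under mass control or entropy dissipation. In the dissipative case they are bounded uniformly in time. For every $r>r_c$ and every smooth bounded domain we construct smooth autonomous systems which conserve mass, or dissipate both mass and entropy, and blow up in finite time. In particular, quadratic intermediate sums suffice in all dimensions, and no larger order suffices for all diffusion coefficients in any dimension $n\ge2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}
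Let $\Omega\subset\R^n$, $n\ge1$, be a smooth bounded domain with outer normal $\nu$. We consider
\begin{equation}\label{sys}
\begin{cases}
\partial_tu_i-d_i\Delta u_i=f_i(u),&(x,t)\in\Omega\times(0,T),\\
\nabla u_i\cdot\nu=0,&(x,t)\in\partial\Omega\times(0,T),\\
u_i(x,0)=u_{i,0}(x),&x\in\Omega,
\end{cases}
\end{equation}
for $u=(u_1,\dots,u_m)$, with $d_i>0$ and bounded nonnegative initial data. We write $d_-=\min_id_i$, $d_+=\max_id_i$ and $|u|=\sum_i|u_i|$. Our assumptions are those of Morgan and Tang \cite{MT20}.
\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
\item\label{A1} The map $f:\R^m\to\R^m$ is locally Lipschitz.
\item\label{A2} $f_i(u)\ge0$ whenever $u\in[0,\infty)^m$ and $u_i=0$.
\item\label{A3} There are $K\ge0$ and continuous convex functions $h_i:[0,\infty)\to[0,\infty)$, each of class $C^2$ on $(0,\infty)$ and with positive derivative somewhere, such that
\[
\sum_{i=1}^mh_i'(u_i)f_i(u)\le K\Big(1+\sum_{i=1}^mh_i(u_i)\Big),\qquad u\in(0,\infty)^m.
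\]
\item\label{A4} There are $r\ge1$ and a lower triangular matrix $(a_{kj})$, with $a_{kj}\ge0$ and $a_{kk}>0$, such that
\[
\sum_{j=1}^ka_{kj}f_j(u)\le C(1+|u|)^r,\qquad k=1,\dots,m,\quad u\in[0,\infty)^m.
\]
\item\label{A5} For some $\mu\geq1$, $f_i(u)\le C(1+|u|^\mu)$ for all $i$ and all $u\in[0,\infty)^m$.
\end{enumerate}
Linear functions $h_i$ in \eqref{A3} give \emph{mass control}, which includes mass dissipation and mass conservation. The choice $h_i(z)=z\log z-z+1$, $K=0$, gives the \emph{entropy inequality} $\sum_if_i(u)\log u_i\le0$. Assumption \eqref{A4} is the \emph{intermediate sum condition} of order $r$. In chemical models $r$ is often much smaller than $\mu$, because the terms of highest degree cancel in the sums.

The question is how large $r$ may be. We recall what is known, and refer to \cite{Pie10} for the earlier history.
\begin{itemize}
\item If all $f_i$ grow at most quadratically, solutions are global in every dimension under mass control \cite{FMT20}; see also \cite{Kan90,CGV19,Sou18}.
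\item Intermediate sums of order $r<1+2/n$ are covered by \cite{Mor89,FMTY21}. Using the improved duality estimate of \cite{CDF14}, Morgan and Tang \cite{MT20} obtained global solutions, uniformly bounded if $K=0$, for $n=r=2$. They also treated general $n$ and $r$ when the $d_i$ are close enough, as measured by a maximal regularity constant.
\item For $n=1$, cubic intermediate sums were treated in \cite{STY23} under the entropy inequality. Under mass control, \cite{YKSTZ} reaches orders slightly above $3$ by means of a Morrey estimate, which is expected there to hold in all dimensions.
\item Bouton, Desvillettes and Dietert \cite{BDD25} treated quadratic intermediate sums with mass dissipation for $n\le4$.
\item Pierre and Schmitt showed that mass dissipation does not prevent blow-up \cite{PS97}, and that any growth $r>2$ allows blow-up if the dimension is large enough \cite{PS23}. Under the entropy inequality, global renormalized solutions exist for any growth \cite{Fis15}; see \cite{AKT26} for a recent account.
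\end{itemize}
To our knowledge, the case $r=2$, $n\ge5$ has remained open, and the threshold for $r$ has not been identified in any fixed dimension. We find this threshold for all $n$ and all diffusion coefficients.

For $R>0$, let $\Lin(R)$ and $\Lout(R)$ be the lowest Dirichlet eigenvalues of $-\Delta+\frac12y\cdot\nabla$ in $\{|y|<R\}$ and in $\{|y|>R\}$, in the space $L^2(e^{-|y|^2/4}dy)$. There is exactly one $\rho_0>0$ with
\begin{equation}\label{match}
\Lin\big(\rho_0/\sqrt{d_-}\big)=\Lout\big(\rho_0/\sqrt{d_+}\big)=:\Lambda ,
\end{equation}
and we define
\begin{equation}\label{rc}
r_c=1+\frac1{1-\Lambda}.
\end{equation}
By Lemma \ref{lem:exp}, $r_c$ depends only on $n$ and $d_+/d_-$. As this ratio goes from $1$ to $\infty$, $r_c$ decreases continuously and strictly from $+\infty$ to the limit $2$ if $n\ge2$, and to the limit $3$ if $n=1$.

At the single value $r=r_c$ we need a condition on the slopes $\ell_i=\lim_{z\to\infty}h_i(z)/z\in(0,\infty]$. It holds under mass control and under the entropy inequality.
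\begin{enumerate}[label=(A\arabic*),ref=A\arabic*,start=6]
\item\label{A6} Either $\ell_i<\infty$ for all $i$ with $d_i=d_-$, or $\ell_i=\infty$ for all $i$.
\end{enumerate}

\begin{theorem}[Boundedness up to the critical exponent]\label{thm1}
Assume \eqref{A1}--\eqref{A5}. Suppose that $r<r_c$, or that $r=r_c$ and \eqref{A6} holds. Then \eqref{sys} has a unique global nonnegative strong solution for all bounded nonnegative initial data. If $K=0$, or more generally if $\sup_{t\ge0}\|h_i(u_i(t))\|_{L^1(\Omega)}<\infty$ for all $i$, then
\[
\sup_{t\ge0}\|u(t)\|_{L^\infty(\Omega)}<\infty .
\]
\end{theorem}

\begin{theorem}[Blow-up above the critical exponent]\label{thm2}
Let $\Omega$ and $d_1,\dots,d_m$ be arbitrary with $d_-<d_+$, and let $r>r_c$. There are $f\in C^\infty(\R^m;\R^m)$, satisfying \eqref{A2} and $|f(u)|\le C(1+|u|^r)$, and smooth nonnegative initial data, for which the solution of \eqref{sys} blows up in finite time. Any one of the following can be imposed on $(0,\infty)^m$:
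\begin{enumerate}[label={\rm(\roman*)}]
\item $\sum_if_i(u)=0$;
\item $\sum_if_i(u)\le0$ and $\sum_if_i(u)\log u_i\le0$;
\item if $m\ge3$: $\sum_if_i(u)=0$ and $\sum_if_i(u)\log(u_i/c_i)\le0$ for some constants $c_i>0$.
\end{enumerate}
\end{theorem}

These systems satisfy \eqref{A1}--\eqref{A5} with $K=0$. Thus, under mass conservation, mass dissipation, mass control or the entropy inequality, \emph{all systems of order $r$ are globally solvable if and only if $r\le r_c$}. The limits of $r_c$ give the following consequence.

\begin{corollary}[Arbitrary diffusion coefficients]\label{cor}
Assume \eqref{A1}--\eqref{A5} with $r\le2$ if $n\ge2$, or $r\le3$ if $n=1$. Then the conclusions of Theorem \ref{thm1} hold for all $d_i>0$. In each dimension, every larger $r$ allows finite-time blow-up once $d_+/d_-$ is large.
\end{corollary}

\begin{remark}\hfill
\begin{itemize}
\item Theorem \ref{thm1} contains both main theorems of \cite{MT20}. Indeed $r_c>2$, and the quasi-uniformity hypothesis of \cite{MT20} is open in $r$, so by Theorem \ref{thm2} it implies $r<r_c$.
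\item The threshold is computable. For $n=3$, cubic intermediate sums are admissible exactly when $d_+/d_-\le4.51\ldots$; see Example \ref{ex3}.
\item We do not decide the case $r=r_c$ when \eqref{A6} fails. Also, the nonlinearities in Theorem \ref{thm2} are not of mass action type, so a particular reaction network may well be globally solvable above $r_c$.
\end{itemize}
\end{remark}

Here is an outline of the proofs. Put $\beta=n-2+2\Lambda$ and $Z=\sum_i(1+h_i(u_i))$.
\begin{description}
\item[\normalfont\itshape Step 1] We test \eqref{A3} with the self-similar solution of $\partial_\tau\phi=\max\{d_-\Delta\phi,d_+\Delta\phi\}$, where $\tau$ is backward time. This gives a monotonicity formula and the Morrey bound $\int_{B_R}Z\le CR^\beta$.
\item[\normalfont\itshape Step 2] We localize the triangular duality argument of \cite{Mor89,MT20}. The result is that $u$ is bounded wherever its scale-invariant $L^1$ averages are small. For $r<r_c$, Step 1 provides this smallness.
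\item[\normalfont\itshape Step 3] For $r=r_c$, concentration would force equality in the monotonicity formula in a limit. Slow and fast species would then be separated by a sharp interface, which is incompatible with \eqref{A4}.
\item[\normalfont\itshape Step 4] For $r>r_c$, a smoothed interface yields a self-similar solution on $\R^n$. We transfer its blow-up to $\Omega$ by the Lyapunov--Perron method.
\end{description}
The equation in Step 1 is Barenblatt's equation of elasto-plastic filtration. Its self-similar solution and anomalous exponent are known \cite{KPV91,AT10}, and related profiles appear in \cite{CS08}; we include a short construction. Combining a monotonicity formula with $\eps$-regularity and rescaled limits is a classical strategy, see e.g. \cite{Str88,GK89}. The idea of choosing a singular solution first and the nonlinearity afterwards comes from \cite{PS97,PS23}.

\medskip
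\noindent{\bf Organization.} Section \ref{sec:exp} studies $r_c$. Section \ref{sec:global} proves Theorem \ref{thm1}, except for one case which is treated in Section \ref{sec:crit}. Theorem \ref{thm2} is proved in Section \ref{sec:blow}, and Section \ref{sec:app} contains applications.

\medskip
\noindent{\bf Notation.} For $z=(x,t)$ we write $Q_R(z)=B_R(x)\times(t-R^2,t]$, and $Q_R=Q_R(0)$. Radial functions of $y$ are identified with functions of $\rho=|y|$. The positive constants $c,C$ may change from line to line. Throughout,
\[
\gamma=2(1-\Lambda)=\frac2{r_c-1},\qquad\beta=n-\gamma .
\]

\section{The critical exponent}\label{sec:exp}
We use the following standard facts. The eigenvalues $\Lin(R)$ and $\Lout(R)$ have positive radial eigenfunctions in the Gaussian space $H^1$, and are continuous in $R$. The first is strictly decreasing and tends to $0$ as $R\to\infty$. The second is strictly increasing. Its limit $\Lambda_0$ as $R\to0$ is $0$ if $n\ge2$, since a point has zero capacity, and is $\frac12$ if $n=1$, with eigenfunction $|y|$. Both eigenvalues equal $1$ at $R=\sqrt{2n}$, with eigenfunctions $\pm(|y|^2-2n)$.

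\begin{lemma}\label{lem:exp}
Equation \eqref{match} has a unique solution. The value $\Lambda$ is a continuous, strictly decreasing function of $d_+/d_-$, which maps $[1,\infty)$ onto $(\Lambda_0,1]$. In particular $0<\beta\le n$.
\end{lemma}
\begin{proof}
In terms of the inverse functions, \eqref{match} says that $\big(\Lin^{-1}(\Lambda)/\Lout^{-1}(\Lambda)\big)^2=d_+/d_-$. The left side is continuous and strictly decreasing in $\Lambda$. It equals $1$ at $\Lambda=1$, and tends to $\infty$ as $\Lambda\downarrow\Lambda_0$.
\end{proof}

Let $M_*(\rho)=d_-$ for $\rho<\rho_0$ and $M_*(\rho)=d_+$ for $\rho\ge\rho_0$. Put $P_*(\rho)=\int_0^\rho\frac{s\,ds}{2M_*(s)}$.

\begin{lemma}[The dual profile]\label{lem:Phi}
There is a positive, radial, decreasing $\Phi\in C^2(\R^n)$ such that
\begin{equation}\label{Phi}
M_*\Delta\Phi+\tfrac12y\cdot\nabla\Phi+\tfrac\beta2\Phi=0,
\end{equation}
with $\Delta\Phi<0$ for $\rho<\rho_0$ and $\Delta\Phi>0$ for $\rho>\rho_0$. Moreover $\Phi+|\nabla\Phi|+|D^2\Phi|\le Ce^{-c\rho^2}$ and $\nabla\Phi\in L^2(e^{P_*}dy)$.
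\end{lemma}
\begin{proof}
Dilate the two eigenfunctions in \eqref{match} by $\sqrt{d_-}$ and $\sqrt{d_+}$. Take the inner one negative and the outer one positive, and normalize them so that their derivatives agree at $\rho_0$. This gives a radial $C^1$ function $\psi$ with $\psi(\rho_0)=0$, $\psi,\psi'\in L^2(e^{-P_*}dy)$, and
\[
M_*\Delta\psi=\tfrac12\rho\psi'-\Lambda\psi,\qquad\text{that is,}\qquad
(\rho^{n-1}e^{-P_*}\psi')'=-\Lambda\rho^{n-1}e^{-P_*}\psi/M_* .
\]
So $\rho^{n-1}e^{-P_*}\psi'$ increases from $0$ on $(0,\rho_0)$ and then decreases. Its limit is $0$, because $\psi'\in L^2(e^{-P_*}dy)$. Hence $\psi'>0$ for $\rho>0$. Integrating from $\rho$ to $\infty$ and using the Cauchy--Schwarz inequality, we get $|\psi|+|\psi'|\le C\rho^Ne^{P_*/2}$ for some $N$ and all large $\rho$.

Set $\Phi=e^{-P_*}(\frac12\rho\psi'-\Lambda\psi)$. The equation for $\psi$ gives
\[
\Phi'=-\frac\beta2e^{-P_*}\psi',\qquad\Delta\Phi=\frac{\Lambda\beta}{2M_*}e^{-P_*}\psi .
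\]
The last expression is continuous since $\psi(\rho_0)=0$. These formulas give \eqref{Phi}, the signs and the bounds. Finally, $\Phi$ decreases to $0$, so it is positive.
\end{proof}

The continuous functions
\begin{equation}\label{omega}
\omega_i=(M_*-d_i)\Delta\Phi\ge0
\end{equation}
vanish in the region where $d_i=M_*$, and are positive elsewhere off the sphere $\rho=\rho_0$.

\section{Global existence and uniform-in-time bounds}\label{sec:global}
A \emph{strong solution} on $[0,T]$ is a bounded function in $C^{2,1}(\overline\Omega\times(0,T])$ which solves \eqref{sys} and attains its initial value in $L^p(\Omega)$ for all $p<\infty$. We recall the classical local theory \cite{Rot84,Pie10}. Under \eqref{A1}, bounded data have a unique maximal strong solution. Its existence time $T_{\max}$ is finite only if it becomes unbounded. On compact subintervals of $[0,T_{\max})$ it depends continuously on the data in $L^\infty$. Under \eqref{A2}, nonnegativity is preserved. So is strict positivity, since $f_i(u)\ge-Cu_i$ on bounded subsets of $[0,\infty)^m$.

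In this section and the next we assume the hypotheses of Theorem \ref{thm1}. Since $r_c>2$, we may suppose that $r>1$. Put
\[
\kappa=\frac2{r-1}\ge\gamma,\qquad H_i=1+h_i(u_i),\qquad Z=\sum_iH_i .
\]
Convexity gives $|u|\le CZ$. Fix $E_0>0$, and let $\mathcal U$ be the set of all strong solutions, on any interval $[0,T]$, with
\[
\min_i\inf_\Omega u_{i,0}>0,\qquad\|u_0\|_{L^\infty(\Omega)}+\sup_{t\le T}\|Z(t)\|_{L^1(\Omega)}\le E_0 .
\]
There is $T_0\in(0,1]$ such that $|u|\le E_0+1$ for $t\le T_0$ and $u\in\mathcal U$. \emph{All constants below are uniform over $\mathcal U$; in particular, they do not depend on $T$.}

We first remove the boundary by reflection. Cover $\overline\Omega$ by finitely many sets $X(B_1)$, where each \emph{chart} $X:B_4\to\overline\Omega$ is either affine or of the form $X(x)=Y(x')-\delta|x_n|\nu(Y(x'))$. Here $Y$ parametrizes a piece of $\partial\Omega$ and $\delta>0$ is small. In boundary normal coordinates the metric has no mixed terms, so its even extension is Lipschitz. By the Neumann condition, $u\circ X$ is $C^{2,1}$. We denote it again by $u$. Then, almost everywhere in $B_4\times(0,T]$,
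\begin{equation}\label{chart}
\partial_tu_i-d_iLu_i=f_i(u),\qquad L=\sigma^{-1}\dv(\sigma G\nabla\,\cdot\,),
\end{equation}
where the function $\sigma$ and the symmetric matrix $G$ are Lipschitz and uniformly positive. The operator $L$ is symmetric for the measure $\sigma\,dx$. By \eqref{A3} and convexity,
\begin{equation}\label{defect}
D:=\sum_id_iLH_i+KZ-\partial_tZ\ge0 .
\end{equation}

Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Let $z_0=(x_0,t_0)\in B_3\times\R$, and let $\tau\in(0,1]$ be such that $t_0-\tau\in(0,T]$. With $y=\tau^{-1/2}G(x_0)^{-1/2}(x-x_0)$, and with $Z,H_i,D$ evaluated at $(x,t_0-\tau)$, define
\begin{align*}
E(z_0,\tau)&=\tau^{-\beta/2}\int\Phi(y)Z\,\chi(x-x_0)\,\sigma\,dx,\\
\mathcal D(z_0,\tau)&=\tau^{-\beta/2}\int\Big(\sum_i\omega_i(y)H_i+\tau\Phi(y)D\Big)\chi(x-x_0)\,\sigma\,dx\ \ge0 .
\end{align*}
Since $\Phi>0$, for $R\le\frac12$ we have
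\begin{equation}\label{lower}
R^{-\beta}\int_{B_R(x_0)}Z(x,t)\,dx\le CE\big((x_0,t+R^2),R^2\big).
\end{equation}

\begin{lemma}[Monotonicity and Morrey bound]\label{lem:mono}
For $x_0\in B_3$, $t\in(0,T]$ and $R\le1$,
\begin{equation}\label{morrey}
\int_{B_R(x_0)}Z(x,t)\,dx\le CR^\beta .
\end{equation}
Whenever the terms are defined, we have $E\le C$ and, for $\tau_1\le\tau_2$ and $A\ge1$,
\begin{gather}
E(z_0,\tau_1)+\int_{\tau_1}^{\tau_2}\mathcal D(z_0,\tau)\frac{d\tau}\tau\le E(z_0,\tau_2)+C\sqrt{\tau_2},\label{mono}\\
E(z_0,\tau)\le C\tau^{-\beta/2}\int_{B_{\min\{1,A\sqrt\tau\}}(x_0)}Z(x,t_0-\tau)\,dx+Ce^{-cA^2}.\label{tail}
\end{gather}
\end{lemma}
\begin{proof}
Fix $x_0$, and let $\mathfrak m$ be the supremum of $R^{-\beta}\int_{B_R(x_0)}Z(t)$ over $t\in(0,T]$ and $R\le1$. It is finite, because $Z$ is bounded and $\beta\le n$. Summation over dyadic annuli gives
\begin{equation}\label{gauss}
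\tau^{-\beta/2}\int_{B_1(x_0)}Ze^{-c|x-x_0|^2/\tau}dx\le C\mathfrak m .
\end{equation}
Let $\phi=\tau^{-\beta/2}\Phi(y)$ and $L_0=G(x_0):D^2$. By \eqref{Phi} and \eqref{omega}, $(\partial_\tau-d_iL_0)\phi=\tau^{-1-\beta/2}\omega_i(y)$. Also $|(L-L_0)\phi|\le C|x-x_0||D^2\phi|+C|\nabla\phi|$. Writing $\chi$ for $\chi(x-x_0)$, we get on $B_1(x_0)$
\[
(\partial_\tau-d_iL-K)(\chi\phi)=\chi\,\tau^{-1-\beta/2}\omega_i(y)+O\big(\tau^{-(1+\beta)/2}e^{-c|x-x_0|^2/\tau}\big).
\]
By \eqref{defect}, integration by parts and \eqref{gauss},
\[
\partial_\tau E=\int D\chi\phi\,\sigma\,dx+\sum_i\int H_i(\partial_\tau-d_iL-K)(\chi\phi)\,\sigma\,dx=\frac{\mathcal D}\tau+O(\mathfrak m\,\tau^{-1/2}).
\]
This proves \eqref{mono} with $C\mathfrak m$ in place of $C$.

Let $\tau_*\le T_0/4$. If $t\le T_0$ or $R^2\ge\tau_*$, then $R^{-\beta}\int_{B_R(x_0)}Z(t)\le C\tau_*^{-\beta/2}$. Otherwise we use \eqref{lower}, the inequality just proved with $\tau_1=R^2$ and $\tau_2=\tau_*$, and the $L^1$ bound on $Z$. Altogether,
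\[
\mathfrak m\le C\tau_*^{-\beta/2}+C\sqrt{\tau_*}\,\mathfrak m .
\]
A small fixed $\tau_*$ gives $\mathfrak m\le C$, hence \eqref{morrey}, \eqref{mono} and $E\le C$. Finally, \eqref{tail} follows from the decay of $\Phi$ and from \eqref{gauss} with a smaller $c$.
\end{proof}

The next lemma is a local form of the duality argument in \cite{Mor89,MT20}.

\begin{lemma}[Triangular systems]\label{lem:tri}
Let $1<p<q<\infty$ with $\frac1p-\frac1q\le\frac1{n+2}$, and let $L$ be an operator on $B_1$ of the form in \eqref{chart}. Suppose that $0\le v_j\in C^{2,1}(\overline{Q_1})$ and
\[
\sum_{j=1}^ka_{kj}(\partial_t-d_jL)v_j\le g\quad\text{in }Q_1,\qquad k=1,\dots,m .
\]
Then $\|v\|_{L^q(Q_{1/2})}\le C\big(\|g\|_{L^p(Q_1)}+\|v\|_{L^p(Q_1)}\big)$. The constant depends on $L$ only through the upper, lower and Lipschitz bounds of $\sigma$ and $G$.
\end{lemma}
\begin{proof}
Let $\zeta\ge0$ be a smooth cutoff, equal to $1$ on $Q_{1/2}$ and to $0$ near the parabolic boundary of $Q_1$. Fix $k$ and a smooth compactly supported $\theta\ge0$ with $\|\theta\|_{L^{q'}(Q_1)}\le1$. Let $\phi\ge0$ solve $-\partial_t\phi-d_kL\phi=\theta$ in $Q_1$, with $\phi=0$ for $|x|=1$ and for $t=0$. Parabolic $L^{q'}$ regularity and the Sobolev embedding \cite[Theorem IV.9.1 and Lemma II.3.3]{LSU68} give
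\[
\|\phi\|_{W^{2,1}_{q'}(Q_1)}+\|\phi\|_{L^{p'}(Q_1)}+\|\nabla\phi\|_{L^{p'}(Q_1)}\le C .
\]
Moreover,
\[
(-\partial_t-d_jL)(\zeta\phi)=\zeta\big(\theta+(d_k-d_j)L\phi\big)+O(\phi+|\nabla\phi|).
\]
Multiply the $k$-th inequality by $\zeta\phi\sigma$ and integrate by parts. This gives
\[
a_{kk}\iint\zeta v_k\theta\,\sigma\le C\sum_{j<k}\|\zeta v_j\|_{L^q}+C\|v\|_{L^p}+C\|g\|_{L^p}.
\]
Take the supremum over $\theta$ and argue by induction on $k$.
\end{proof}

For $q\ge1$ define the scale-invariant averages
\[
N_q(z,R)=R^\kappa\Big(\frac1{|Q_R|}\iint_{Q_R(z)}|u|^q\Big)^{1/q}.
\]

\begin{lemma}[$\eps$-regularity]\label{lem:eps}
Let $q>\max\{r,(n+2)(r-1)\}$. There are $\eps_0,R_1\in(0,1)$ with the following property. Suppose that $R\le R_1$, that $\overline{Q_R(z)}\subset B_3\times(0,T]$, and that $N_1(z',\rho)\le\eps_0$ for all $Q_\rho(z')\subset Q_R(z)$. Then $N_q(z,R/2)\le1$.
\end{lemma}
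\begin{proof}
Let $Q_\rho(z')\subset Q_R(z)$ and $v(x,t)=\rho^\kappa u(x'+\rho x,t'+\rho^2t)$. Since $\kappa r=\kappa+2$, \eqref{A4} allows us to apply Lemma \ref{lem:tri} with $p=q/r$ and $g=C(\rho^{\kappa+2}+|v|^r)$. Using $\|v\|_{L^p}\le\eta\|v\|_{L^q}+C_\eta\|v\|_{L^1}$, we get, for every $\eta>0$,
\begin{equation}\label{step}
N_q(z',\rho/2)\le CN_q(z',\rho)^r+\eta N_q(z',\rho)+C_\eta\eps_0+CR^{\kappa+2}.
\end{equation}
For $0<s\le R$ put $\mathcal N(s)=\sup\{N_q(z',\rho):Q_{2\rho}(z')\subset Q_s(z)\}$. If $Q_{2\rho}(z')\subset Q_s(z)$, cover $Q_\rho(z')$ by $C(n)$ cylinders $Q_{\rho/8}(z'')$ with $z''\in Q_\rho(z')$. Then $Q_{\rho/2}(z'')\subset Q_s(z)$, so $N_q(z'',\rho/4)\le\mathcal N(s)$. Apply \eqref{step} to each $(z'',\rho/4)$, with a small fixed $\eta$. We obtain
\[
\mathcal N(s)\le C_1\mathcal N(s)^r+\tfrac12\mathcal N(s)+C_1(\eps_0+R_1^{\kappa+2}).
\]
Choose $\delta\in(0,1)$ with $C_1\delta^{r-1}\le\frac18$, and then $\eps_0,R_1$ with $C_1(\eps_0+R_1^{\kappa+2})\le\delta/4$. Then $\mathcal N$ never takes the value $\delta$. On the other hand $u$ is uniformly continuous on $Q_R(z)$, so parabolic dilation about $z$ shows that $\mathcal N$ is continuous, with $\mathcal N(0+)=0$. Hence $N_q(z,R/2)\le\mathcal N(R)<\delta$.
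\end{proof}

\begin{proposition}[Non-concentration]\label{prop:small}
For every $\eps>0$ there is $R_0>0$ such that $N_1(z,R)\le\eps$ for all $u\in\mathcal U$, all charts, all $z\in B_2\times[T_0/2,T]$ and all $R\le R_0$.
\end{proposition}
\begin{proof}
By \eqref{morrey}, $N_1(z,R)\le CR^{\kappa-\gamma}$. This settles the case $r<r_c$, in which $\kappa>\gamma$. If $r=r_c$ and all $\ell_i=\infty$, then $|u|\le\eta Z+C_\eta$ for every $\eta>0$, so $N_1(z,R)\le C\eta+C_\eta R^\kappa$. The remaining case of \eqref{A6} is proved in Section \ref{sec:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first show that $\mathcal U$ is bounded in $L^\infty$. Take $q$ as in Lemma \ref{lem:eps} with $p:=q/\mu>(n+2)/2$. Proposition \ref{prop:small}, Lemma \ref{lem:eps} and a finite covering give $s\in(0,T_0)$ such that
\[
\|u\|_{L^q(\Omega\times(t-s,t))}\le C\qquad\text{for all }t\in[T_0,T].
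\]
The Neumann heat semigroup maps $L^p(\Omega)$ to $L^\infty(\Omega)$ with norm at most $C\tau^{-n/(2p)}$ at times $\tau\le1$. By \eqref{A5} and Duhamel's formula,
\[
\|u(t)\|_{L^\infty}\le Cs^{-n/2}\|u(t-s)\|_{L^1}+C\int_{t-s}^t(t-t')^{-n/(2p)}\big\|1+|u(t')|^\mu\big\|_{L^p}dt'\le C .
\]
So all $u\in\mathcal U$ satisfy $|u|\le C(E_0)$.

Now let $u$ be the maximal solution with bounded nonnegative data $u_0$, and let $T<T_{\max}$. The solutions with data $u_{i,0}+\delta$ converge to $u$ uniformly on $\Omega\times[0,T]$ as $\delta\downarrow0$. They satisfy $\frac d{dt}\int_\Omega Z\le K\int_\Omega Z$. Hence $\|Z(t)\|_{L^1}\le Ce^{Kt}$ for $u$, and $\|u\|_{L^\infty(\Omega\times(0,T))}$ is bounded in terms of $\|u_0\|_{L^\infty}$ and $\sup_{t\le T}\|Z(t)\|_{L^1}$ alone. All the assertions follow.
\end{proof}

\section{The critical case}\label{sec:crit}
Here $r=r_c<\infty$, so that $\kappa=\gamma$ and $d_-<d_+$. We put $\mathcal S=\{i:d_i=d_-\}$ and assume $\ell_i<\infty$ for $i\in\mathcal S$. We need a lower bound that expresses the spreading of mass.

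\begin{lemma}\label{lem:spread}
Let $\bar H_i=\bar H_i(t)\,dt$ be nonnegative Radon measures on $\R^n\times(-\infty,0)$ such that $\bar Z=\sum_i\bar H_i$ satisfies $\partial_t\bar Z=\sum_id_i\Delta\bar H_i$. For each ball $B\subset\R^n$ and each $A>0$ there is $C$ such that, for all $x_1\in\R^n$, $t_1\le0$ and $\varrho>0$,
\[
\bar Z\big(B_{A\varrho}(x_1)\times(t_1-4\varrho^2,t_1-3\varrho^2)\big)\le C\bar Z\big((x_1+\varrho B)\times(t_1-2\varrho^2,t_1-\varrho^2)\big).
\]
\end{lemma}
\begin{proof}
By scaling, let $(x_1,t_1)=0$ and $\varrho=1$. Let $x_B$ be the centre of $B$, and put
\[
s=-\tfrac32-t>0,\qquad w=\Big(1-\frac{|x-x_B|^2}{bs}\Big)_+,\qquad\psi=s^{-N}w^3 .
\]
Choose $b$ so large that $\psi>0$ on $\overline{B_A}\times[-4,-3]$. We compute
\[
\partial_t\psi+d_i\Delta\psi=s^{-N-1}w\Big[Nw^2-3w(1-w)+\frac{d_i}b\big(24(1-w)-6nw\big)\Big].
\]
The bracket is positive for small $w$, and for all other $w\le1$ if $N$ is large. Thus $\int\psi\,d\bar Z(t)$ is nondecreasing in $t<-\frac32$, outside a null set. For $s$ in a compact interval close to $0$, the function $\psi$ is bounded and supported in $B$. Averaging in time gives the claim.
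\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:small}]
Suppose that the proposition fails.

\medskip
\noindent{\bf Step 1. A limit without loss.} There are a chart, a sequence of solutions in $\mathcal U$, points $x_k\in B_2$, times $t_k'\ge T_0/4$ and radii $R_k\to0$ with $R_k^{-\beta}\int_{B_{R_k}(x_k)}Z(t_k')\ge c$. Let $t_k=t_k'+R_k^2$ and $z_k=(x_k,t_k)$. By \eqref{lower} and \eqref{mono}, for large $k$,
\[
E(z_k,\tau)\ge c\quad\text{for }R_k^2\le\tau\le R_k,\qquad\int_{R_k^2}^{R_k}\mathcal D(z_k,\tau)\frac{d\tau}\tau\le C .
\]
Split $[R_k^2,R_k]$ into $\lfloor|\log R_k|^{1/2}\rfloor$ intervals of equal logarithmic length. On one of them, which we write as $[\lambda_k^2/A_k,\lambda_k^2A_k]$, the integral of $\mathcal D\,d\tau/\tau$ tends to $0$. Here $\lambda_k\to0$ and $A_k\to\infty$.

Pass to a subsequence along which $x_k$ converges. A fixed linear change of the chart variable affects only the constants in Section \ref{sec:global}, and $\sigma$ may be multiplied by a constant. So we may assume that $G(x_k)\to I$ and $\sigma(x_k)\to1$. Define
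\[
(u^k,H_i^k,Z^k)=\lambda_k^\gamma(u,H_i,Z),\qquad(f^k,D^k)=\lambda_k^{\gamma+2}(f(u),D),
\]
with the right sides evaluated at $(x_k+\lambda_kx,t_k+\lambda_k^2t)$. The quantities $E$, $\mathcal D$ and $N_q$ are invariant under this rescaling, and the error in \eqref{mono} becomes $C\lambda_k\sqrt{\tau_2}$. The rescaled operators satisfy $L^k\varphi\to\Delta\varphi$ uniformly for $\varphi\in C^2_c$.

By \eqref{morrey}, a subsequence of $H_i^k$ converges weakly to a measure $\bar H_i=\bar H_i(t)\,dt$ on $\R^n\times(-\infty,0)$. The sum $\bar Z=\sum_i\bar H_i$ satisfies $\bar Z(t)(B_R(x))\le CR^\beta$ for a.e. $t$. By \eqref{tail} and $E\ge c$, we have $\bar Z\ne0$. The choice of $\lambda_k$ gives $D^k\to0$ in $L^1_{\rm loc}$, and therefore
\[
\partial_t\bar Z=\sum_id_i\Delta\bar H_i,\qquad\omega_i\big(x/\sqrt{-t}\big)\,\bar H_i=0 .
\]
Let $\mathcal P=\{|x|<\rho_0\sqrt{-t}\}$ and $\Sigma=\{|x|=\rho_0\sqrt{-t}\}$, both within $\{t<0\}$. By \eqref{omega},
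\begin{equation}\label{sep}
\bar H_i=0\ \text{ in }\mathcal P\ \text{ if }i\notin\mathcal S,\qquad\bar H_i=0\ \text{ outside }\mathcal P\cup\Sigma\ \text{ if }i\in\mathcal S .
\end{equation}

\medskip
\noindent{\bf Step 2. The reactions are bounded in $L^1$ near $\Sigma$.} Fix $z_1=(x_1,t_1)\in\Sigma$. Applying \eqref{mono} with centre $z_1$ and passing to the limit, we get
\begin{equation}\label{second}
\sum_i\iint_{0<t_1-t<1}(t_1-t)^{-1-\beta/2}\,\omega_i\Big(\frac{x-x_1}{\sqrt{t_1-t}}\Big)\,d\bar H_i<\infty .
\end{equation}
Let $B$ be the unit ball centred at $-(2\rho_0+2)x_1/|x_1|$, and let
\[
Q'_\varrho=(x_1+\varrho B)\times(t_1-2\varrho^2,t_1-\varrho^2).
\]
For small $\varrho$ we have $|x|<|x_1|$ on $Q'_\varrho$, so $Q'_\varrho\subset\mathcal P$. By \eqref{sep}, only indices $i\in\mathcal S$ contribute to $\bar Z$ there. On $Q'_\varrho$ the quotient $|x-x_1|/\sqrt{t_1-t}$ stays in a fixed compact subset of $(\rho_0,\infty)$, where $\omega_i\ge c$ for $i\in\mathcal S$. Thus \eqref{second} gives $\varrho^{-2-\beta}\bar Z(Q'_\varrho)\to0$. By Lemma \ref{lem:spread}, for each $A$,
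\begin{equation}\label{dens}
\varrho^{-2-\beta}\bar Z\big(B_{A\varrho}(x_1)\times(t_1-4\varrho^2,t_1-3\varrho^2)\big)\to0\qquad\text{as }\varrho\to0 .
\end{equation}

Let $\varrho$ be small, $|x-x_1|\le\varrho$, $|t-t_1|\le\varrho^2$ and $R\le\varrho$. Use \eqref{lower}, then \eqref{mono} back to a time $t''\in(t_1-4\varrho^2,t_1-3\varrho^2)$, and then \eqref{tail}. Averaging over $t''$ gives, for large $A$,
\[
R^{-\beta}\int_{B_R(x)}Z^k(t)\le C\varrho^{-2-\beta}\int_{t_1-4\varrho^2}^{t_1-3\varrho^2}\!\int_{B_{A\varrho}(x_1)}Z^k+Ce^{-cA^2}+C\lambda_k ,
\]
where $C$ does not depend on $A$, $\varrho$ or $k$. Choose $A$ large, then $\varrho$ small using \eqref{dens}, and then $k$ large. The right side becomes as small as we wish. So Lemma \ref{lem:eps} applies to the cylinder corresponding to $Q_\varrho(x_1,t_1+\varrho^2/8)$. It shows that $u^k$ is bounded in $L^r$ in a neighbourhood of $z_1$.

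By \eqref{A4}, for each $l$ the function
\[
C\big(\lambda_k^{\gamma+2}+|u^k|^r\big)-\sum_{j\le l}a_{lj}f_j^k
\]
is nonnegative. Its integral against a cutoff supported near $z_1$ is bounded, because $f_j^k=(\partial_t-d_jL^k)u_j^k$. It is therefore bounded in $L^1$ near $z_1$. Since $(a_{lj})$ is invertible, so is $f^k$.

\medskip
\noindent{\bf Step 3. The slow species vanish.} For $i\in\mathcal S$ and any $\eta>0$ we have $|H_i^k-\ell_iu_i^k|\le\eta u_i^k+C_\eta\lambda_k^\gamma$. Hence $\ell_iu_i^k$ converges weakly to $\bar H_i$. Put $V=\sum_{i\in\mathcal S}\bar H_i$. By Step 2, the distribution $\partial_tV-d_-\Delta V$ is a Radon measure near $\Sigma$. By \eqref{sep} and the equation for $\bar Z$, it vanishes off $\Sigma$. So it annihilates every $C^2_c$ function that vanishes on $\Sigma$.

With $\tau=-t$, the function $\varphi=\tau^{-\beta/2}\big(\Phi(x/\sqrt\tau)-\Phi(\rho_0)\big)$ vanishes on $\Sigma$. On $\mathcal P\cup\Sigma$, which contains the support of $V$, we have $\varphi\ge0$ and, by \eqref{Phi},
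\[
(\partial_\tau-d_-\Delta)\varphi=\tfrac\beta2\Phi(\rho_0)\tau^{-1-\beta/2}.
\]
Therefore $J(\tau)=\int\varphi\,dV(-\tau)\ge0$ satisfies, in the sense of distributions,
\[
J'(\tau)=\tfrac\beta2\Phi(\rho_0)\tau^{-1-\beta/2}\int dV(-\tau)\ge\frac c\tau J(\tau).
\]
The Morrey bound shows that $J$ is bounded on $(0,\infty)$. So the nondecreasing function $\tau^{-c}J$ tends to $0$ at infinity. It follows that $J=0$, and then that $V=0$. By \eqref{sep}, $\bar Z=0$ in $\mathcal P$. Lemma \ref{lem:spread}, with $(x_1,t_1)=0$, $B=B_{\rho_0}$ and arbitrary $A,\varrho$, now gives $\bar Z=0$. This contradicts Step 1.
\end{proof}

\section{Finite-time blow-up}\label{sec:blow}
Let $\mathcal H=(\R^n\times(-\infty,0])\setminus\{0\}$, and on $\mathcal H$ put
\[
\mathcal R=|x|^2-t,\qquad\xi=|x|^2/\mathcal R\in[0,1].
\]
We call $g$ \emph{homogeneous of degree $-k$} if $g(sx,s^2t)=s^{-k}g(x,t)$ for all $s>0$. The smooth functions on $\mathcal H$ that are radial in $x$ and homogeneous of degree $-k$ are exactly the functions $\mathcal R^{-k/2}\hat g(\xi)$ with $\hat g\in C^\infty([0,1])$. To see this, restrict to $|x|=1$ near $\xi=1$, and to $t=-1$ near $\xi=0$. In this section $\kappa$ denotes the exponent given by the next lemma.

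\begin{lemma}[Self-similar concentration]\label{lem:profile}
Let $r>r_c$. For every sufficiently small $\eta\ge0$ there are $\kappa\in(\frac2{r-1},n)$ and $\hat M,\hat Z\in C^\infty([0,1])$, with $d_-<\hat M<d_+$, $\hat M'>0$ and $\hat Z>0$ on $[0,1]$, such that $M^*=\hat M(\xi)$ and $Z^*=\mathcal R^{-\kappa/2}\hat Z(\xi)$ satisfy
\begin{equation}\label{Zeq}
\partial_tZ^*-\Delta(M^*Z^*)=-\eta Z^*/\mathcal R\qquad\text{on }\mathcal H .
\end{equation}
\end{lemma}
\begin{proof}
For a radial $M$ with values in $[d_-,d_+]$, put $P=\int_0^\rho\frac{s\,ds}{2M(s)}$ and
\[
\mathcal Q_{M,\eta}(\varphi)=2\int_{\R^n}\Big(|\nabla\varphi|^2+\frac{\eta\varphi^2}{M(1+\rho^2)}\Big)e^Pdy\ \Big/\int_{\R^n}\frac{\varphi^2}Me^Pdy .
\]
The function $\varphi_\eps=(\Phi-\eps)_+$ has compact support, and \eqref{Phi} gives
\[
\int|\nabla\varphi_\eps|^2e^{P_*}=\frac\beta2\int\Phi\varphi_\eps\,e^{P_*}/M_* .
\]
The left side stays bounded as $\eps\to0$. Hence $\Phi\in L^2(e^{P_*}dy)$ and $\mathcal Q_{M_*,0}(\varphi_\eps)\to\beta$. Since $r>r_c$, we have $\beta<n-\frac2{r-1}$, and we fix $\eps$ with $\mathcal Q_{M_*,0}(\varphi_\eps)<n-\frac2{r-1}$. The nondecreasing step function $M_*$ is an a.e. limit of functions $M=\hat M(\rho^2/(1+\rho^2))$ with $\hat M$ as in the statement. For one such $M$ and all small $\eta\ge0$ we therefore have
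\[
\beta':=\inf_{\varphi\text{ radial}}\mathcal Q_{M,\eta}(\varphi)<n-\frac2{r-1}.
\]
The inequality $\int|\nabla\varphi|^2e^P\ge\int(\frac14|\nabla P|^2+\frac12\Delta P)\varphi^2e^P$ shows that $H^1(e^Pdy)$ embeds compactly in $L^2(e^Pdy)$. So $\beta'>0$, and the infimum is attained at a smooth positive radial $\varphi\in H^1(e^Pdy)$.

Put $\kappa=n-\beta'$ and $\zeta=e^P\varphi/M$. For any pair $\zeta,\varphi$ related in this way,
\[
\mathcal A\zeta:=\Delta(M\zeta)-\frac\kappa2\zeta-\frac\rho2\zeta'-\frac{\eta\zeta}{1+\rho^2}=\dv(e^P\nabla\varphi)+\Big(\frac{\beta'}2-\frac\eta{1+\rho^2}\Big)\frac{e^P\varphi}M .
\]
For the minimizer, $\mathcal A\zeta=0$. This says that $Z^*=(-t)^{-\kappa/2}\zeta(x/\sqrt{-t})$ solves \eqref{Zeq} for $t<0$.

It remains to extend $Z^*$ to $t=0$. Let $\bar\zeta=\rho^{-\kappa}-\rho^{-\kappa-1}$ and $\bar\varphi=e^{-P}M\bar\zeta$. For large $\rho$,
\[
\mathcal A\bar\zeta=-\tfrac12\rho^{-\kappa-1}+O(\rho^{-\kappa-2})<0 .
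\]
The Wronskian $W=\rho^{n-1}e^P(\varphi'\bar\varphi-\varphi\bar\varphi')$ thus satisfies $W'=-\rho^{n-1}\varphi\,\mathcal A\bar\zeta>0$ for large $\rho$. By the Cauchy--Schwarz inequality it is integrable at infinity, so it is negative there. Hence $\zeta/\bar\zeta$ is eventually decreasing, and $Z^*\le C|x|^{-\kappa}$. The coefficients of \eqref{Zeq} are smooth on $\mathcal H$. By interior Schauder estimates, $Z^*$ extends smoothly to $\mathcal H$. It is positive there by the strong maximum principle.
\end{proof}

Let $\mathsf D=\operatorname{diag}(d_1,\dots,d_m)$. The next lemma transfers self-similar blow-up to an arbitrary domain.

\begin{lemma}[Transfer to bounded domains]\label{lem:transfer}
Let $\kappa>0$ and $p=1+2/\kappa$. Let $f^0\in C^1(\R^m;\R^m)$ satisfy $f^0(su)=s^pf^0(u)$ for $s>0$. Suppose that $\partial_tu-\mathsf D\Delta u=f^0(u)$ has a smooth solution $u^*:\mathcal H\to(0,\infty)^m$ which is homogeneous of degree $-\kappa$. If $f-f^0\in C^1_c$, then the solution of \eqref{sys} blows up in finite time for some bounded nonnegative initial data.
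\end{lemma}
\begin{proof}
Assume $0\in\Omega$ and put $U=u^*(\cdot,-1)$. Let $\mathcal X=L^\infty(\R^n;\R^m)$ with norm $\max_i\|v_i\|_{L^\infty}$. Let $C_0\subset\mathcal X$ be the subspace of continuous functions that vanish at infinity.

\medskip
\noindent{\bf Step 1. The linearized flow.} The matrix $\mathsf V=Df^0(u^*)$ is homogeneous of degree $-2$, and $|\mathsf V|\le C/\mathcal R$. For $\varphi\in\mathcal X$, solve $\partial_tv-\mathsf D\Delta v=\mathsf Vv$ on $\R^n$ with $v(-1)=\varphi$, and set
\[
S(s)\varphi=s^\kappa v(s\,\cdot,-s^2),\qquad0<s<1 .
\]
By homogeneity, $S(s)S(s')=S(ss')$. Write $v=b+b_1$, where $b$ solves the heat equations $\partial_tb=\mathsf D\Delta b$ with datum $\varphi$. For $-1\le t\le-s^2$, Duhamel's formula gives
\begin{equation}\label{b}
\|b(t)\|\le\|\varphi\|,\qquad(1+|x|^2)|b_1|+|\nabla b_1|\le C_s\|\varphi\| .
\end{equation}
Thus $S(s)$ is the sum of an operator of norm at most $s^\kappa$ and a compact operator with range in $C_0$.

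It follows that the spectrum of $S(\frac12)$ in $\{|z|>2^{-\kappa}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\theta\in(2^{-\kappa},1)$ such that the circle $|z|=\theta$ does not meet the spectrum. Let $\Pi$ be the real, finite rank spectral projection for $|z|>\theta$, and let $\mathcal X_u=\Pi\mathcal X$. Every $\varphi\in\mathcal X_u$ can be written as $S(2^{-j})\varphi_j$ with $\|\varphi_j\|\le C\theta^{-j}\|\varphi\|$. Its distance from $C_0$ is therefore at most $C(2^{-\kappa}/\theta)^j\|\varphi\|$ for every $j$. Hence $\mathcal X_u\subset C_0$.

Put $C_\Pi=\|\Pi\|+\|I-\Pi\|$. Fix $j$ so large that $s=2^{-j}$, $\Theta=\theta^j$ and $S=S(s)$ satisfy
\begin{equation}\label{dich}
\|S|_{\ker\Pi}\|\le\frac\Theta2,\qquad\|(S|_{\mathcal X_u})^{-1}\|\le\frac1{2\Theta},\qquad s^\kappa\le\frac\Theta{16C_\Pi}.
\end{equation}
From now on, constants may depend on $s$.

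\medskip
\noindent{\bf Step 2. The nonlinear flow.} For small $\lambda>0$ let $\Omega_\lambda=\Omega/\lambda$ and $f^\lambda(w)=\lambda^{\kappa+2}f(\lambda^{-\kappa}w)$. Then $|f^\lambda-f^0|\le C\lambda^{\kappa+2}$ and $|Df^\lambda-Df^0|\le C\lambda^2$. For $v\in\mathcal X$, let $w$ solve the Neumann problem
\[
\partial_tw-\mathsf D\Delta w=f^\lambda(w)\quad\text{in }\Omega_\lambda\times(-1,-s^2],\qquad w(-1)=U+v .
\]
Define $\mathcal T_\lambda(v)=s^\kappa w(s\,\cdot,-s^2)-U$ on $\Omega_{s\lambda}$, and $\mathcal T_\lambda(v)=0$ elsewhere. We claim that, for some $\delta>0$ and all small $\lambda$, the map $\mathcal T_\lambda$ is defined on $\{\|v\|\le\delta\}$ and satisfies there
\begin{equation}\label{claim}
\|\mathcal T_\lambda(0)\|\le C\lambda^\kappa,\qquad\operatorname{Lip}(\mathcal T_\lambda-S)\le3s^\kappa .
\end{equation}

Let $\chi_\lambda(x)=\chi(\lambda x)$, where now $\chi\in C_c^\infty(\Omega)$, $0\le\chi\le1$ and $\chi=1$ near $0$. The function $\chi_\lambda u^*$ satisfies the Neumann condition and differs from $u^*$ by $O(\lambda^\kappa)$. It solves the equation for $w$ up to an error $O(\lambda^{\kappa+2})$. The Neumann heat semigroups are contractions in $L^\infty$. So Gronwall's lemma shows that, for small $\delta$ and $\lambda$, $w$ exists and $|w-u^*|\le C(\|v\|+\lambda^\kappa)$. This gives the first bound in \eqref{claim}.

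Let $w$ and $\tilde w$ correspond to $v$ and $\tilde v$, and put $\varphi=v-\tilde v$. The difference $w-\tilde w$ solves a linear Neumann problem whose potential is $\mathsf V+o(1)$, uniformly as $\delta,\lambda\to0$. Let $b,b_1$ be as in Step 1, and let $b_\lambda$ solve the Neumann heat equations in $\Omega_\lambda$ with datum $\varphi$. We have $|b-b_\lambda|\le C\|\varphi\|$. Comparison with a multiple of $|x|^2+2nd_i(t+1)$ on a ball $B_{c/\lambda}\subset\Omega_\lambda$ then gives
\[
|b-b_\lambda|\le C\lambda^2(1+|x|^2)\|\varphi\|\qquad\text{in }\Omega_\lambda .
\]
The function $\tilde b=b_\lambda+\chi_\lambda b_1$ satisfies the Neumann condition and has datum $\varphi$. By \eqref{b} and the decay of $\mathsf V$,
\[
(\partial_t-\mathsf D\Delta-\mathsf V)\tilde b=\mathsf V(\chi_\lambda b-b_\lambda)+O(\lambda\|\varphi\|)=O(\lambda\|\varphi\|).
\]
Gronwall's lemma gives $w-\tilde w-\tilde b=o(1)\|\varphi\|$ in $\Omega_\lambda$. After extending $b_\lambda$ by zero, we also have on $\R^n$
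\[
\|\tilde b-(b+b_1)\|=\|b_\lambda-b-(1-\chi_\lambda)b_1\|\le(2+C\lambda^2)\|\varphi\| .
\]
Evaluating at $t=-s^2$ and multiplying by $s^\kappa$ proves the second bound in \eqref{claim}.

\medskip
\noindent{\bf Step 3. A decaying orbit.} The space $\mathcal X_u\subset C_0$ has finite dimension. So there is $\chi_0\in C_c^\infty(\R^n;[0,1])$ with $\|S\|\,\|(1-\chi_0)v\|\le s^\kappa\|v\|$ for $v\in\mathcal X_u$. Let $\lambda_k=s^k\lambda_0$ with $\lambda_0$ small, and put
\[
F_0(v)=\mathcal T_{\lambda_0}(\chi_0v)-Sv\quad(v\in\mathcal X_u),\qquad F_k(v)=\mathcal T_{\lambda_k}(v)-Sv\quad(k\ge1).
\]
By \eqref{dich} and \eqref{claim}, $\operatorname{Lip}F_k\le\Theta/(4C_\Pi)$ and $\|F_k(0)\|\le C\lambda_0^\kappa\Theta^k$. Consider the equations
\[
v_k=\sum_{l<k}S^{k-1-l}(I-\Pi)F_l(v_l)-\sum_{l\ge k}(S|_{\mathcal X_u})^{k-1-l}\,\Pi F_l(v_l),\qquad k\ge0,
\]
for sequences with $v_0\in\mathcal X_u$ and norm $\sup_k\Theta^{-k}\|v_k\|\le\delta$. By \eqref{dich}, the right side has norm at most $2C_\Pi\Theta^{-1}\sup_l\Theta^{-l}\|F_l(v_l)\|$, and the same bound holds for differences. For small $\lambda_0$ it is therefore a contraction of this set, with constant $\frac12$. The fixed point satisfies $v_{k+1}=Sv_k+F_k(v_k)$ and $\|v_k\|\le C\lambda_0^\kappa\Theta^k$.

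For small $\lambda_0$, the function $U+\chi_0v_0$ is nonnegative. Take
\[
u_0(x)=\lambda_0^{-\kappa}(U+\chi_0v_0)(x/\lambda_0).
\]
By the definition of $\mathcal T_\lambda$, the solution of \eqref{sys} exists on $[0,\lambda_0^2)$ and satisfies
\[
u(x,\lambda_0^2-\lambda_k^2)=\lambda_k^{-\kappa}(U+v_k)(x/\lambda_k),\qquad x\in\Omega,\quad k\ge1 .
\]
Since $v_k\to0$, it blows up at time $\lambda_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Relabel so that $d_1=d_-$ and $d_2=d_+$. We use two components for (i) and (ii), and three for (iii). For all other indices we set $f_i=0$ and $u_{i,0}=1$. Apply Lemma \ref{lem:profile} with $\eta=0$ for (i), and with a small $\eta>0$ otherwise. Then $p=1+2/\kappa<r$. Put
\[
u_1^*=\frac{d_2-M^*}{d_2-d_1}Z^*,\qquad u_2^*=\frac{M^*-d_1}{d_2-d_1}Z^* .
\]
These functions are positive, with $u_1^*+u_2^*=Z^*$ and $d_1u_1^*+d_2u_2^*=M^*Z^*$.

The functions $(\partial_t-d_1\Delta)u_1^*$ and $Z^*/\mathcal R$ are smooth on $\mathcal H$, radial, and homogeneous of degree $-\kappa p$. Moreover, $\hat M$ is a diffeomorphism onto a compact interval $I\subset(d_1,d_2)$. Hence there are smooth functions $g_1$ and $g_0>0$ on $I$ with
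\[
(\partial_t-d_1\Delta)u_1^*=(Z^*)^pg_1(M^*),\qquad Z^*/\mathcal R=(Z^*)^pg_0(M^*).
\]
Extend them smoothly to $[d_1,d_2]$, keeping $g_0>0$, and let $g_2=-g_1-\eta g_0$. By \eqref{Zeq}, $(\partial_t-d_2\Delta)u_2^*=(Z^*)^pg_2(M^*)$.

For $u_1,u_2>0$ write $Z=u_1+u_2$ and $M=(d_1u_1+d_2u_2)/Z$. Take $0\le\chi_1\in C_c^\infty((d_1,d_2))$ equal to $1$ on $I$. Take a smooth $\chi_2\ge0$ equal to $0$ on $(-\infty,Z_0]$ and to $1$ on $[Z_0+1,\infty)$, where $Z_0\geq1$. Define, for $i=1,2$,
\[
f_i^0(u)=Z^p\chi_1(M)g_i(M),\qquad f_i(u)=\chi_2(Z)f_i^0(u),
\]
and extend by zero outside the open positive quadrant. Then $f$ is smooth, satisfies \eqref{A2} and $|f|\le C|u|^p$, and Lemma \ref{lem:transfer} applies. If $\eta=0$, then (i) holds. If $\eta>0$, then $f_1+f_2\le0$. On the support of $f$ the quantities $\log(u_i/Z)$ are bounded, so
\[
\sum_if_i\log u_i\le Z^p\chi_1(M)\chi_2(Z)\big(C-\eta g_0(M)\log Z\big)\le0
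\]
when $Z_0$ is large. This is (ii).

For (iii), let
\[
u_3^*(t)=\eta\int_{-\infty}^te^{(t-t')d_3\Delta}(Z^*/\mathcal R)(t')\,dt' .
\]
The source is bounded by $C\mathcal R^{-1-\kappa/2}$ with $0<\kappa<n$. It is therefore locally integrable at the origin, and the integral converges at $-\infty$. So $u_3^*$ is smooth and positive on $\mathcal H$, and homogeneous of degree $-\kappa$. In particular $u_3^*/Z^*$ has compact range in $(0,\infty)$. Let $0\le\chi_3\in C_c^\infty((0,\infty))$ equal $1$ on this range. Put $g_3=\eta g_0$ and
\[
f_i^0=Z^p\chi_1(M)\chi_3(u_3/Z)g_i(M),\qquad f_i=\chi_2(Z)f_i^0,\qquad i=1,2,3 .
\]
Lemma \ref{lem:transfer} applies again, and $\sum_if_i=0$. With $c_i=1$ for $i\ne3$,
\[
\sum_if_i\log\frac{u_i}{c_i}=\sum_if_i\log\frac{u_i}Z-f_3\log c_3\le Z^p\chi_1\chi_2\chi_3\,(C-\eta g_0\log c_3)\le0
\]
when $c_3$ is large. In all three cases, restarting the solution at a small positive time gives smooth nonnegative initial data.
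\end{proof}

\section{Applications}\label{sec:app}
\begin{example}[A reversible reaction]\label{ex1}
Consider
\[
p_1S_1+\dots+p_kS_k\rightleftharpoons q_1S_{k+1}+\dots+q_lS_{k+l}
\]
with positive integer coefficients, ordered so that $r:=\sum_jq_j\le\sum_ip_i$. Mass action kinetics gives $f_i=-p_iW$ and $f_{k+j}=q_jW$, where $W=k_+\prod_iu_i^{p_i}-k_-\prod_ju_{k+j}^{q_j}$ and $k_\pm>0$. The mass with weights $1/(kp_i)$ and $1/(lq_j)$ is conserved. Since $f_i\le C|u|^r$ for $i\le k$ and $q_jf_1+p_1f_{k+j}=0$, condition \eqref{A4} holds with order $r$. By Theorem \ref{thm1}, solutions are global and uniformly bounded whenever $r\le r_c$.

In particular, if one side of the reaction has at most two molecules, this is true in every dimension and for all diffusion coefficients. For such reactions, \cite{MT20} treats $n=2$ and \cite{BDD25} treats $n\le4$.
\end{example}

\begin{example}[A network with entropy]\label{ex2}
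The cycle $S_1+S_2\to3S_1\to2S_1+S_3\to2S_2\to S_1+S_2$ was studied for $n=2$ in \cite{MT20}. With unit rate constants and $(w_1,w_2,w_3,w_4)=(u_1u_2,u_1^3,u_1^2u_3,u_2^2)$,
\[
f_1=2w_1-w_2-2w_3+w_4,\qquad f_2=-w_1+2w_3-w_4,\qquad f_3=w_2-w_3 .
\]
The sums $f_1$, $f_1+f_2$ and $f_1+f_2+f_3$ are bounded above by $C|u|^2$. With $w_5=w_1$,
\[
\sum_if_i\log u_i=\sum_{j=1}^4w_j\log\frac{w_{j+1}}{w_j}\le\sum_{j=1}^4(w_{j+1}-w_j)=0 .
\]
Corollary \ref{cor} gives uniformly bounded solutions for all $n$ and all $d_i>0$.
\end{example}

\begin{example}[Cubic intermediate sums in three dimensions]\label{ex3}
Let $n=3$. The value $r_c=3$ corresponds to $\Lambda=\frac12$. The outer eigenfunction is then $\rho-2/\rho$, which vanishes at $\rho^2=2$. The inner eigenfunction is
\[
1-\sum_{k\ge1}\frac{s^k}{k!\,(4k^2-1)},\qquad s=\frac{\rho^2}4,
\]
whose only positive zero is $s_*=2.25\ldots$. By the proof of Lemma \ref{lem:exp},
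\[
r_c\ge3\quad\Longleftrightarrow\quad d_+/d_-\le2s_*=4.51\ldots
\]
For instance, the reaction $\mathrm O_2+2\mathrm N_2\rightleftharpoons2\mathrm N+2\mathrm{NO}$, discussed in \cite{AKT26}, falls under Example \ref{ex1} with $r=3$. Its solutions in three dimensions are global and uniformly bounded whenever $d_+/d_-\le2s_*$. For every larger ratio, Theorem \ref{thm2} provides a mass conserving system of at most cubic growth that blows up.
\end{example}

\end{document}
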